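\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Hd}{\mathscr{H}^d}
\newcommand{\J}{\mathscr{J}}
\newcommand{\LL}{\mathscr{L}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Next}{Next}

\title[A parametrized $d$-TST]{A parametrized $d$-dimensional Analyst's Travelling Salesman Theorem for general sets in Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jones characterized the subsets of rectifiable curves by a square sum of $\beta$-numbers. Hyde and Villa proved a $d$-dimensional version for general sets in $\R^n$, in which the curve is replaced by a topologically stable set that carries no parametrization.

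We prove a version with parametrized surfaces. For every bounded subset $E$ of a Hilbert space,
\[
\diam(E)^d+\sum_Q\beta_E^{d,p}(C_0B_Q)^2\ell(Q)^d\sim\inf_f\int_{[0,1]^d}\sup_{y\ne x}\frac{|f(x)-f(y)|^d}{|x-y|^d}\,dx,
\]
where $f$ ranges over the continuous maps of $[0,1]^d$ whose image contains $E$. The constants do not depend on the ambient dimension, and in $\R^n$ our sum is comparable to Hyde's. In particular, every Lipschitz image of a cube has a finite sum, however degenerate the map, and finiteness of the sum is preserved by Lipschitz maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Analyst's Travelling Salesman Theorem}
Throughout, $H$ is a real separable Hilbert space and $1\le d<\dim H$ is an integer. Let $\rho\le 1/1000$ be the absolute constant used to build Christ--David cubes, and fix $C_0\ge 10/\rho$.

Let $E\subseteq H$ be bounded, with at least two points, and let $k_0$ be the largest integer with $\rho^{k_0}>\diam E$. For $k\ge k_0$ choose a maximal $\rho^k$-separated set $X_k\subseteq E$. We write $\mathscr D^E$ for the set of pairs $Q=(x_Q,k)$ with $x_Q\in X_k$, which we call cubes, and put $\ell(Q)=\rho^k$ and $B_Q=B(x_Q,\ell(Q))$.

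For a ball $B$ of radius $r_B$, let $\beta_{E,\infty}(B)$ be the infimum over lines $P$ of $\sup_{x\in E\cap B}\dist(x,P)/r_B$. The following is due to Jones \cite{J} in the plane, Okikiolu \cite{O} in $\R^n$ and Schul \cite{S} in Hilbert space (see also \cite{K}).

\begin{thm}\label{t:Jones}
The infimum of the lengths of curves $f:[0,1]\to H$ whose image contains $E$ is comparable to
\[\diam E+\sum_{Q\in\mathscr D^E}\beta_{E,\infty}(C_0B_Q)^2\ell(Q).\]
\end{thm}

\subsection{Sets of higher dimension}
A $d$-dimensional version of Theorem \ref{t:Jones} needs a substitute for $\beta_{E,\infty}$ and a substitute for curves. David and Semmes \cite{DS} developed the theory for Ahlfors regular sets, using $L^p$ averages with $1\le p<p(d)$. Here $p(d)=2d/(d-2)$ if $d>2$, and $p(d)=\infty$ otherwise.

\medskip\noindent\textbf{Lower content regular sets.}
A set $F$ is \emph{$(c,d)$-lower content regular} if $\Hd_\infty(F\cap B(x,r))\ge cr^d$ for $x\in F$ and $0<r\le\diam F$. For such sets Azzam and Schul \cite{AS} introduced
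\begin{equation}\label{e:check}
\check\beta^{d,p}_F(B)^p=\inf_P\frac1{r_B^d}\int_0^1\Hd_\infty(\{x\in F\cap B:\dist(x,P)>tr_B\})\,t^{p-1}\,dt,
\end{equation}
where $P$ ranges over $d$-planes. They compared
\begin{equation}\label{e:sum}
\check\J(F)=\diam(F)^d+\sum_{Q\in\mathscr D^F}\check\beta_F^{d,p}(C_0B_Q)^2\ell(Q)^d
\end{equation}
with $\Hd(F)$ plus an error term, and Hyde \cite{H2} extended this to Hilbert space. Villa \cite{V} showed in $\R^n$ that no error term is needed for topologically stable surfaces, that is, sets whose measure cannot be destroyed by local deformations. He also showed that $F$ lies in such a surface, of measure comparable to $\check\J(F)$.

\medskip\noindent\textbf{General sets.}
Following Hyde \cite{H1}, call a cover of $E\cap B$ by balls of bounded radii \emph{good} if the following holds for $x\in E\cap B$ and $0<r<r_B$. The sum of $r_{B'}^d$ over the balls $B'$ that meet $E\cap B\cap B(x,r)$ is at least $c_1r^d$, and the terms with $r_{B'}\le r$ contribute at most $c_2r^d$. The constants $c_1<10^{-3d}$ and $c_2$ depend only on $d$. The \emph{restricted content} of $A\subseteq E\cap B$ is the infimum over good covers of $\sum_{B'\cap A\ne\emptyset}r_{B'}^d$. Using it in place of $\Hd_\infty$ in \eqref{e:check} and \eqref{e:sum} defines $\tilde\beta^{d,p}_E$ and $\tilde\J(E)$.

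\begin{thm}[Hyde \cite{H1}]\label{t:Hyde}
Let $E\subseteq\R^n$ be bounded and $1\le p<p(d)$. With constants depending on $n$:
\begin{enumerate}
\item if $F\supseteq E$ is $(c_1,d)$-lower content regular, then $\tilde\J(E)\lesssim\check\J(F)$;
\item there is such a set $F$ with $\check\J(F)\lesssim\tilde\J(E)$.
\end{enumerate}
\end{thm}

With Villa's theorem, this places $E$ in a topologically stable surface of measure comparable to $\tilde\J(E)$.

\medskip\noindent\textbf{Parametrized surfaces.}
These results produce no map from a cube onto the covering surface. Nor do they apply to a general Lipschitz image of $[0,1]^d$, which may have lower dimensional parts at all scales. For $d\ge2$ the two obvious classes of maps are both unsuitable. Continuous $W^{1,d}$ maps can fill cubes of any dimension \cite{HT}. Lipschitz maps cover too little: Badger and Schul \cite[Section 1]{BS} describe a Cantor set in $\R^3$ with $\sum_Q\ell(Q)^2<\infty$, and report a proof by Alberti and Cs\"ornyei that it lies in no Lipschitz image of $\R^2$. Sufficient conditions for bi-Lipschitz and Lipschitz parametrizations are given in \cite{DT} and \cite{BS}. In the other direction, Badger, Krandel and Vellis \cite{BKV} showed that Lipschitz images, and $W^{1,q}$ images with $q>d$, have true tangent planes almost everywhere.

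\subsection{Main results}
We show that the square sum corresponds exactly to a class of maps lying between Lipschitz and $W^{1,d}$.

\begin{defn}
For continuous $f:[0,1]^d\to H$, let
\[
\Lip f(x)=\sup_{y\ne x}\frac{|f(x)-f(y)|}{|x-y|},\qquad \LL(f)=\int_{[0,1]^d}\Lip f(x)^d\,dx.
\]
\end{defn}

The supremum is over the whole cube, so $\Lip f$ is a maximal function of Calder\'on type. We also use a new $\beta$-number, which involves no content and is monotone in $E$.

\begin{defn}
Let $P$ be a $d$-plane. A finite set $\{x_i\}$ is \emph{$P$-separated} if the balls $B(x_i,2\dist(x_i,P))$ are pairwise disjoint. Let
\[
\beta^{d,p}_E(B,P)^p=\sup\Big\{\sum_i\Big(\frac{\dist(x_i,P)}{r_B}\Big)^{d+p}:\{x_i\}\subseteq E\cap B\text{ is $P$-separated}\Big\},
\]
and let $\beta^{d,p}_E(B)$ be the infimum of $\beta^{d,p}_E(B,P)$ over the planes $P$ that meet $B$. Put
\[
\J(E)=\diam(E)^d+\sum_{Q\in\mathscr D^E}\beta^{d,p}_E(C_0B_Q)^2\ell(Q)^d,
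\]
with $\J(E)=0$ if $E$ is a point.
\end{defn}

In the next three theorems the constants depend only on $d$, $p$ and $C_0$.

\begin{thm}\label{t:nec}
Let $1\le p<p(d)$. If $E\subseteq f([0,1]^d)$ and $\LL(f)<\infty$, then
\[\J(E)\lesssim\LL(f).\]
Moreover, $E$ lies in a compact $(4^{-d},d)$-lower content regular set $F$ with $\Hd(F)+\check\J(F)\lesssim\LL(f)$.
\end{thm}

\begin{thm}\label{t:suf}
Let $1\le p<\infty$. If $\J(E)<\infty$, there is a continuous $f:[0,1]^d\to H$ with $E\subseteq f([0,1]^d)$ and $\LL(f)\lesssim\J(E)$.
\end{thm}

Together they give the Travelling Salesman Theorem.

\begin{thm}\label{t:TST}
Let $1\le p<p(d)$. For every bounded $E\subseteq H$,
\[\J(E)\sim\inf\{\LL(f):E\subseteq f([0,1]^d)\}.\]
\end{thm}

\begin{cor}
Let $1\le p<p(d)$.
\begin{enumerate}
\item If $f:[0,1]^d\to H$ is $L$-Lipschitz, then $\J(f([0,1]^d))\lesssim L^d$.
\item If $g:E\to H$ is $L$-Lipschitz, then $\J(g(E))\lesssim L^d\J(E)$.
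\item If $H=\R^n$, then $\J(E)\sim_n\tilde\J(E)$. Thus Theorem \ref{t:TST} also holds for Hyde's sum.
\end{enumerate}
\end{cor}

\begin{proof}
In (1) we have $\LL(f)\le L^d$. For (2), extend $g$ by Kirszbraun's theorem and use $\LL(g\circ f)\le L^d\LL(f)$. For (3), Lemma \ref{l:beta} below gives $\J(E)\lesssim\tilde\J(E)$. Conversely, Theorems \ref{t:suf} and \ref{t:nec} give $F\supseteq E$ with $\check\J(F)\lesssim\J(E)$, and Theorem \ref{t:Hyde}(1) applies.
\end{proof}

\begin{rem}
Hyde conjectured in \cite[Section 2.3]{H1} that Theorem \ref{t:Hyde} holds in Hilbert space. Our theorems and Lemma \ref{l:beta} prove its second part there, and prove its first part with $\J$ in place of $\tilde\J$ and a larger $C_0$ on the right. We do not characterize the subsets of Lipschitz images: by the example above, $\J(E)<\infty$ is necessary for this but not sufficient.
\end{rem}

The main difficulty in Theorem \ref{t:nec} is that $Df$ may degenerate. We reduce to Lipschitz maps and straighten their coordinates one at a time. Where this fails, the map is slow in at least two directions and can be reparametrized at a small fraction of the cost. What remains is a union of Lipschitz families of curves, which we treat by one-dimensional arguments. For Theorem \ref{t:suf} we build a corona decomposition of $E$ and insert its parts into nested cubes. Neither proof uses Theorem \ref{t:Hyde}.

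\section{Preliminaries}

\subsection{Notation}
Balls are closed. Implicit constants may depend on $d,p,C_0$ and on indicated parameters, but never on $\dim H$. We let $\Hd_s(A)$ be the infimum of $\sum\diam(U_i)^d$ over countable covers of $A$ by sets of diameter at most $s$, and $\Hd=\sup_s\Hd_s$. A $d$-dimensional disc of radius $r$ has content $\Hd_\infty$ equal to $(2r)^d$. Dyadic cubes in $\R^d$ are half open, with side length $\ell(I)$ and volume $|I|$, and $\Delta$ is the set of those contained in $[0,1)^d$. We use Kirszbraun's extension theorem for maps between Hilbert spaces freely.

\subsection{Two known theorems}
Let $\mathrm{BWGL}(F,\e_0)$ be the set of $Q\in\mathscr D^F$ for which there is no $d$-plane $P$ such that, with $B=10^6B_Q$, the set $F\cap B$ lies within $\e_0r_B$ of $P$ and $P\cap B$ lies within $\e_0r_B$ of $F$.

\begin{thm}[{\cite{AS}, \cite[Theorem 1.6]{H2}}]\label{t:AS}
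Let $1\le p<p(d)$ and $c>0$. There is $\e_0=\e_0(d,p,c,C_0)>0$ such that every compact $(c,d)$-lower content regular $F\subseteq H$ satisfies
\[\check\J(F)\lesssim_c\Hd(F)+\sum_{Q\in\mathrm{BWGL}(F,\e_0)}\ell(Q)^d.\]
\end{thm}

Theorems \ref{t:Hyde} and \ref{t:AS} were stated for Christ--David cubes. When the top cube is the whole set, the sums involve only the centres and sizes of the cubes, which gives the forms used here.

\begin{thm}[Dorronsoro \cite{D}]\label{t:D}
Let $g:\R^d\to H$ be $L$-Lipschitz. Let $A_I$ be the best affine approximation to $g$ in $L^2(3I)$, and let $\Omega(I)^2=\ell(I)^{-d-2}\int_{3I}|g-A_I|^2$. Then $\sum_{I\in\Delta}\Omega(I)^2|I|\lesssim L^2$.
\end{thm}

For scalar functions in $W^{1,2}(\R^d)$, Dorronsoro bounds this sum by a multiple of the Dirichlet integral. The version above follows by cutting off $g-g(0)$ and summing over an orthonormal basis of $H$.

\subsection{Preliminaries with $\beta$-numbers}
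Suppose $\{x_i\}$ is $P$-separated and lies in a ball of radius $R$, and that $d_i=\dist(x_i,P)\le R$. The discs in $P$ of radius $d_i$ around the projections of the $x_i$ are disjoint, so
\begin{equation}\label{e:pack}
\sum_id_i^d\le(2R)^d.
\end{equation}

\begin{lem}\label{l:beta}
Let $B$ be centred on $E$ and $1\le p<\infty$.
\begin{enumerate}
\item $\beta_E^{d,1}(B)\lesssim\beta_E^{d,p}(B)\lesssim1$.
\item $\beta_E^{d,p}(B)\lesssim\tilde\beta_E^{d,p}(B)$.
\item If $F\supseteq E$ is bounded and $(c,d)$-lower content regular, then $\J(E)\lesssim_c\check\J(F)$, where $\check\J$ is formed with $3C_0/\rho$ in place of $C_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{e:pack} and H\"older's inequality.

For (3), let $Q\in\mathscr D^E$ and $B=C_0B_Q$. Choose $Q'\in\mathscr D^F$ with $\ell(Q')=\rho\ell(Q)$ and $x_Q\in B_{Q'}$. The map $Q\mapsto Q'$ is injective and $2B\subseteq(3C_0/\rho)B_{Q'}$. Rescale so that $r_B=1$, fix a plane $P$, and let $A_t=\{x\in F\cap2B:\dist(x,P)>t\}$. It suffices to prove
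\[\beta_E^{d,p}(B)^p\lesssim_c\int_0^1\Hd_\infty(A_t)t^{p-1}\,dt.\]
If $P$ misses $B$, then $A_t\supseteq F\cap\frac12B$ for $t<1/2$ and we use (1). Otherwise let $\{x_i\}\subseteq E\cap B$ be $P$-separated, so that $d_i\le2$. We claim that
\[\sum_{d_i>2t}d_i^d\lesssim_c\Hd_\infty(A_t).\]
For these $i$, the set $F_i=F\cap B(x_i,d_i/4)$ lies in $A_t$. Take any cover of $A_t$. For a member $U$, the indices such that $U$ meets $F_i$ and $\diam U\ge d_i/4$ contribute $\lesssim\diam(U)^d$, by \eqref{e:pack}. For each remaining $i$, the members meeting $F_i$ lie in $B(x_i,d_i/2)$ and satisfy $\sum\diam(U)^d\gtrsim_cd_i^d$. These balls are disjoint, which proves the claim. Integrating it in $t$ gives (3).

The same argument proves (2). Replace $F$ by $E\cap B$, consider only good covers, and use the lower bound in their definition in place of lower regularity.
\end{proof}

\section{Proof of Theorem \ref{t:nec}}

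\subsection{Pieces and shadows}

\begin{defn}
Let $0\le j\le d$ and $L\ge1$. A \emph{$(j,L)$-piece} of \emph{size} $r(\Gamma)$ is a set $\Gamma=g(I)$, where $I\subseteq\R^d$ is a closed axis-parallel cube of side $r(\Gamma)$, the map $g:\R^d\to H$ is $L$-Lipschitz, and there are orthonormal $v_1,\dots,v_j$ with $\langle g(x),v_i\rangle=x_i$ for $i\le j$. The data $g$ and $I$ are part of the piece.

The \emph{cost} of a countable family $\mathscr F$ of pieces is $\sum_{\Gamma\in\mathscr F}r(\Gamma)^d$. The family \emph{shadows $X$ below $r$} if for all $x\in X$ and $0<s\le r$ there is $\Gamma\in\mathscr F$ with
\[\dist(x,\Gamma)\le s\le r(\Gamma).\]
To shadow a piece means to shadow it below its size.
\end{defn}

A flat $d$-dimensional cube in $H$ is a $(j,1)$-piece for every $j$. An $L$-Lipschitz image of a cube of side $r$ is a $(0,1)$-piece of size $Lr$. For $a\ge1$, let $a\mathscr F$ be obtained by dilating each cube $I$ by $a$ about its centre. This multiplies the cost by $a^d$. The following two facts are immediate.

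\begin{itemize}
\item[(S1)] Suppose that for $x$ in a dense subset of $X$ and $0<s\le r$ there is $\Gamma\in\mathscr F$ with $\dist(x,\Gamma)\le as$ and $r(\Gamma)\ge s/a$. Then $2a^2\mathscr F$ shadows $X$ below $r$.
\item[(S2)] If $\mathscr F$ shadows $X$ below $r$, and $\mathscr F_\Gamma$ shadows $\Gamma$ for each $\Gamma\in\mathscr F$, then $2\bigcup_\Gamma\mathscr F_\Gamma$ shadows $X$ below $r$.
\end{itemize}

\begin{lem}\label{l:first}
If $\LL(f)\le1$, then $f([0,1]^d)$ has diameter $\lesssim1$ and is shadowed below $1$ by $(0,1)$-pieces of cost $\lesssim1$.
\end{lem}

\begin{proof}
The diameter bound holds because $\inf\Lip f\le1$. Let $\mathscr T_0=\{[0,1)^d\}$. For $k\ge1$, let $\mathscr T_k$ consist of the maximal $I\in\Delta$ with $\inf_I\Lip f>2^k$. For $I\in\mathscr T_k$, Kirszbraun's theorem places $f(I\cap\{\Lip f\le2^{k+2}\})$ in a $(0,1)$-piece of size $2^{k+2}\ell(I)$. The total cost is
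\[\lesssim1+\sum_{k\ge1}2^{kd}|\{\Lip f>2^k\}|\lesssim1.\]

Let $x\in[0,1)^d$ and $0<s\le1$. Put $a_k=2^k\ell(I_k)$ if $x\in I_k\in\mathscr T_k$, and $a_k=0$ if there is no such cube. Since $a_0=1$ and $a_k\to0$, there is $k$ with $a_k\ge s>a_{k+1}$. Let $J$ be the parent of $I_{k+1}$ if that cube exists, and a very small dyadic cube containing $x$ otherwise. Then $J\subseteq I_k$, $\ell(J)\le2^{-k}s$ and $\inf_J\Lip f\le2^{k+1}$. Any $y\in J$ with $\Lip f(y)\le2^{k+2}$ satisfies $|f(x)-f(y)|\lesssim s$. Now apply (S1).
\end{proof}

\subsection{Straightening coordinates}
The next lemma is the heart of the proof. It uses a corona decomposition of a Lipschitz map, as in \cite{DS2}. Straightening a Lipschitz map by bi-Lipschitz changes of variable also appears in \cite{AS2}. The point here is to make the degenerate part cheap.

\begin{lem}\label{l:step}
Let $0\le j\le d-2$, $L\ge1$ and $\theta>0$. There are $L'$ and $C$, depending on $d,L,\theta$, such that every $(j,L)$-piece of size $r$ is shadowed by the union of a family of $(0,1)$-pieces of cost at most $\theta r^d$ and a family of $(j+1,L')$-pieces of cost at most $Cr^d$.
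\end{lem}

\begin{proof}
Implicit constants in this proof depend only on $d$ and $L$. After scaling and translating, the piece is $g([0,1]^d)$. Let $A_I$ and $\Omega(I)$ be as in Theorem \ref{t:D}, so $\Omega(I)\lesssim1$. Let $M_I$ be the average of $Dg$ over $I$, and put
\[\omega(I)=\Omega(I)+|M_I-DA_I|,\qquad\mu(I)=\max_{b>j}|M_Ie_b|.\]

\medskip\noindent\textbf{Step 1: choosing a threshold.}
If $J\subseteq3I$ and $\ell(I)/2\le\ell(J)\le\ell(I)$, then $|A_I-A_J|\lesssim(\Omega(I)+\Omega(J))\ell(I)$ on $J$. Hence, if $I=J_0\supset J_1\supset\cdots$ are successive dyadic cubes whose closures contain $x$,
\begin{equation}\label{e:tele}
|g(x)-A_I(x)|\lesssim\sum_m\Omega(J_m)\ell(J_m).
\end{equation}
The divergence theorem, \eqref{e:tele} and the Cauchy--Schwarz inequality give
\[
|M_I-DA_I|\lesssim\sum_{\substack{J\subseteq I\\ \bar J\cap\partial I\ne\emptyset}}\Omega(J)\frac{|J|}{|I|}
\lesssim\Big(\sum_{J\subseteq I}\Big(\frac{\ell(J)}{\ell(I)}\Big)^{1/2}\Omega(J)^2\frac{|J|}{|I|}\Big)^{1/2}.
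\]
Therefore $\sum_{I\in\Delta}\omega(I)^2|I|\lesssim1$.

Let $C_1=C_1(d,L)$ be the constant in \eqref{e:tree} below. Given $\e>0$, put $\delta=\e/(4C_1)$, call $I$ \emph{rough} if $\omega(I)>\delta$, and let $\Theta(\e)$ be the sum of the volumes of the rough cubes. Then $\sum_m4^{-m}\Theta(2^{-m})\lesssim1$. So, given a large integer $N$, we can fix $\e=2^{-m}$ with $N\le m\le2N$ and
\begin{equation}\label{e:pigeon}
\e^2\Theta(\e)\lesssim1/N.
\end{equation}

\medskip\noindent\textbf{Step 2: stopping times.}
We partition $\Delta$ into trees, starting with the top $[0,1)^d$. The tree $S$ with top $T$ is defined as follows.
\begin{itemize}
\item If $T$ is rough, then $S=\{T\}$.
\item If $T$ is not rough and $\mu(T)\le\e$, then $S$ is \emph{slow}. It consists of the $I\subseteq T$ such that every $J$ with $I\subseteq J\subseteq T$ is not rough and has $\mu(J)\le2\e$.
\item Otherwise $S$ is \emph{fast}. Choose $b>j$ with $|M_Te_b|>\e$ and put $v=M_Te_b/|M_Te_b|$. Define $S$ as in the slow case, with the condition $\langle M_Je_b,v\rangle\ge\e/2$ in place of $\mu(J)\le2\e$.
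\end{itemize}
The maximal subcubes of $T$ that are not in $S$ become new tops.

If a top $T'$ follows a top $T$ and neither is rough, then $|M_{T'}-M_T|\ge\e/2$. Orthogonality of the differences of the martingale $(M_I)$ therefore gives
\begin{equation}\label{e:alltops}
\sum_T|T|\lesssim1+\Theta(\e)+\e^{-2}\lesssim\e^{-2}.
\end{equation}
Slow tops obey a better bound. A top that follows a slow top is rough or has $\mu>2\e$. So the number of slow tops containing $x$ is at most one, plus the number of rough cubes containing $x$, plus the number of upcrossings of $[\e,2\e]$ by $\mu$ along the cubes containing $x$. As $\mu$ is a submartingale with values in $[0,L]$, Doob's upcrossing inequality and \eqref{e:pigeon} give
\begin{equation}\label{e:slow}
\e^2\sum_{T\text{ slow}}|T|\le\e^2(1+\Theta(\e)+L/\e)\lesssim1/N.
\end{equation}

\medskip\noindent\textbf{Step 3: increments along a tree.}
Let $S$ be slow or fast, with top $T$, and let $d_S(x)=\inf\{\ell(I):x\in I\in S\}$ for $x\in T$. We claim that for $x,y\in T$ there is $I\in S$ with
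\begin{equation}\label{e:tree}
|g(x)-g(y)-M_I(x-y)|\le C_1\big(\delta|x-y|+d_S(x)+d_S(y)\big).
\end{equation}
If $|x-y|_\infty\le\max\{d_S(x),d_S(y)\}$, take $I=T$. Otherwise let $I\ni x$ and $J\ni y$ be the dyadic cubes of the least side length $\ell\ge|x-y|_\infty$. Both are in $S$, and $J\subseteq3I$. By \eqref{e:tele},
\[|g(x)-A_I(x)|\lesssim\delta\ell+d_S(x),\qquad|g(y)-A_J(y)|\lesssim\delta\ell+d_S(y).\]
Since $|A_I(y)-A_J(y)|\lesssim\delta\ell$ and $|M_I-DA_I|\le\delta$, the claim follows, with $C_1$ independent of $\delta$.

\medskip\noindent\textbf{Step 4: slow trees.}
Let $\Lambda x=(x_1,\dots,x_j,\e x_{j+1},\dots,\e x_d)$. By \eqref{e:tree},
\[|g(x)-g(y)|\lesssim|\Lambda x-\Lambda y|+d_S(x)+d_S(y)\qquad(x,y\in T).\]
Let $(\mathbf e_x)_{x\in T}$ be the standard basis of $\ell^2(T)$. The last inequality says that $(\Lambda x,d_S(x)\mathbf e_x)\mapsto g(x)$ is Lipschitz on a subset of $\R^d\oplus\ell^2(T)$. Extend this map and restrict it to $\R^d$. We obtain $g_S:\R^d\to H$, with Lipschitz constant $\lesssim1$, such that $|g_S(\Lambda x)-g(x)|\lesssim d_S(x)$ on $T$.

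The box $\Lambda T$ is a union of $\e^{-j}$ cubes of side $\e\ell(T)$. Their images under $g_S$ lie in $(0,1)$-pieces of size $\sim\e\ell(T)$, whose cost is $\lesssim\e^{d-j}|T|\le\e^2|T|$. By \eqref{e:slow}, all slow trees together cost $\lesssim1/N$.

\medskip\noindent\textbf{Step 5: fast trees.}
Since $b>j$, the vector $v$ is orthogonal to $v_1,\dots,v_j$. Let $\phi=\langle g,v\rangle$, and define the sublinear function
\[q(w)=\max\{\xi\cdot w:|\xi|\le L,\ \xi_b\ge\e/2\}+\e|w|/4.\]
By \eqref{e:tree}, $\phi(x)-\phi(y)\le q(x-y)+C_1d_S(x)+C_1d_S(y)$ on $T$. Hence
\[u(x)=\inf_{y\in T}\big(\phi(y)+C_1d_S(y)+q(x-y)\big)\]
satisfies $|u-\phi|\le C_1d_S$ on $T$, and $u(x)-u(y)\le q(x-y)$ on $\R^d$. In particular $u$ is $2L$-Lipschitz. Since $q(-e_b)\le-\e/4$, we also have $u(x+te_b)-u(x)\ge\e t/4$ for $t\ge0$.

The map $\Phi$ that replaces $x_b$ by $u(x)$ is thus a bijection of $\R^d$, with Lipschitz constant $\lesssim1$, whose inverse has Lipschitz constant $\lesssim1/\e$. Put $g_S=(g+(u-\phi)v)\circ\Phi^{-1}$. Then $\langle g_S(y),v_i\rangle=y_i$ for $i\le j$, $\langle g_S(y),v\rangle=y_b$, and $|g_S(\Phi(x))-g(x)|\lesssim d_S(x)$ on $T$. After a permutation of coordinates, $g_S(\Phi(T))$ lies in a $(j+1,L')$-piece of size $\sim\ell(T)$, with $L'\sim4^N$.

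\medskip\noindent\textbf{Step 6: conclusion.}
For every top $T$ and every dyadic $I\subseteq T$ with $\ell(I)\ge\e\ell(T)$, add a flat cube of side $\ell(I)$ that meets $g(I)$. By \eqref{e:alltops}, these and the pieces of Step 5 have cost bounded in terms of $d,L,N$.

Given $x\in[0,1)^d$ and $0<s\le1$, take $I\ni x$ with $s/2<\ell(I)\le s$. Let $S$ be its tree and $T$ the top of $S$. If $\ell(I)\ge\e\ell(T)$, use the flat cube of $I$. Otherwise $S$ is slow or fast and $d_S(x)\le s$, and we use Step 4 or Step 5. In each case a piece of size $\gtrsim s$ passes within $\lesssim s$ of $g(x)$, with constants independent of $N$. Apply (S1) and take $N$ large.
\end{proof}

\begin{lem}\label{l:iterate}
There is $L=L(d)$ such that every $(0,1)$-piece of size $r$ is shadowed by $(d-1,L)$-pieces of cost $\lesssim r^d$.
\end{lem}

\begin{proof}
We claim that for $j\le d-1$ and $\theta>0$ there are $L_j,C_j$ such that every $(0,1)$-piece of size $r$ is shadowed by $(0,1)$-pieces of cost at most $\theta r^d$ together with $(j,L_j)$-pieces of cost at most $C_jr^d$. This is trivial for $j=0$. To pass from $j$ to $j+1$, use the claim with $2^{-d-1}\theta$, apply Lemma \ref{l:step} with $2^{-d-1}\theta/C_j$ to each $(j,L_j)$-piece, and use (S2).

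Now take $j=d-1$, $\theta=4^{-d}$ and $r=1$. Let $\mathscr F_0$ consist of the given piece. Applying the claim to all members of $\mathscr F_{m-1}$ produces $(0,1)$-pieces $\mathscr F_m$ of cost at most $4^{-md}$, and $(d-1,L_{d-1})$-pieces $\mathscr G_m$ of cost $\lesssim4^{-md}$.

Given $x_0$ in the original piece and $s\le1$, choose successively $x_m\in\Gamma_m\in\mathscr F_m\cup\mathscr G_m$ with $|x_m-x_{m-1}|\le2^{-m}s\le r(\Gamma_m)$, and stop when $\Gamma_m\in\mathscr G_m$. This must happen, because members of $\mathscr F_m$ have size at most $4^{-m}$. Hence $\bigcup_m2^m\mathscr G_m$ shadows the piece, and its cost is $\lesssim1$.
\end{proof}

\subsection{Families of curves}
For the rest of this section, $r$ denotes a power of $2$.

\begin{defn}
A point $x\in X$ is \emph{$(\e,r)$-full} for $X$ if there is a $d$-plane $P\ni x$ such that every $w\in P\cap B(x,r)$ is the orthogonal projection onto $P$ of a point of $X\cap B(w,\e r)$.

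A family $(W_r)_{r\le R}$ of sets is \emph{$K$-thin} if $W_r$ can be covered by $N_r$ balls of radius $Kr$, where $\sum_rN_rr^d\le K$.
\end{defn}

For sets of diameter $\lesssim1$, the choice of $R\sim1$ affects only $K$, so we will not specify it.

\begin{lem}\label{l:curves}
Let $\Gamma$ be a $(d-1,L)$-piece of size $1$ and $0<\e<1$. The sets of points that are not $(\e,r)$-full for $\Gamma$ form a $K$-thin family, with $K=K(d,L,\e)$.
\end{lem}

\begin{proof}
Write $H=\R^{d-1}\oplus H'$ and $\Gamma=g([0,1]^d)$, where $g(x,t)=(x,\gamma_x(t))$. Let $\lambda=2\sqrt dL$. We will choose $\Lambda$ large and then $\delta$ small, in terms of $d,L,\e$. The \emph{excess} of $t_1<t_2<t_3$ for a curve $\gamma$ is
\[|\gamma(t_1)-\gamma(t_2)|+|\gamma(t_2)-\gamma(t_3)|-|\gamma(t_1)-\gamma(t_3)|.\]
As in \cite{O,S}, we control excesses by telescoping inscribed lengths. Fix $x$ and let $\mathscr P_2(x)=\{0,1\}$. For $r\le1$, obtain $\mathscr P_r(x)$ from $\mathscr P_{2r}(x)$ as follows: while some triple in $[0,1]$ has excess greater than $\delta r$ for $\gamma_x$, and $(t_1,t_3)$ misses the current set, add that triple. Each addition lengthens the inscribed polygon by more than $\delta r$, and $\gamma_x$ has length at most $L$. Hence
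\begin{equation}\label{e:partition}
\sum_{r\le1}r\,\#\mathscr P_r(x)\le4+6L/\delta.
\end{equation}

Let $r\le1/2$, $z=(x_0,t_0)\in[0,1]^d$ and $I=x_0+[-2r,2r]^{d-1}$. Consider three conditions.
\begin{enumerate}
\item $I\subseteq[0,1]^{d-1}$.
\item There is a linear map $A:\R^{d-1}\to H'$ with $|\gamma_x(t_0)-\gamma_{x_0}(t_0)-A(x-x_0)|\le\delta r$ for $x\in I$.
\item Each cube of side $\delta r$ in $I$ contains a point $x$ such that $|\gamma_x(t)-\gamma_x(t_0)|>2\Lambda r$ for all $t\in\mathscr P_r(x)$.
\end{enumerate}

\medskip\noindent\textbf{Claim 1.} The points $g(z)$ for which some condition fails form a thin family.

For (1), $z$ lies in one of $\lesssim r^{1-d}$ cubes of side $r$. If (2) fails, let $J\in\Delta$ have side $2r$ and $z\in\bar J$. Then $\sup_{3J}|g-A_J|>\delta r/2$. As $g-A_J$ is $CL$-Lipschitz, $\Omega(J)\gtrsim_{\delta,L}1$, and Theorem \ref{t:D} applies.

If (3) fails, there is a cube $I_z\subseteq[-1,2]^{d-1}$ of side $\delta r$ such that for each $x\in I_z$ the point $g(z)$ is within $K_0r$ of $g(\{x\}\times\mathscr P_r(x))$, where $K_0=2\Lambda+\lambda$. Let $Z_r$ be a maximal set of such $z$ whose images are $3K_0r$-separated. Then $\sum_{z\in Z_r}1_{I_z}(x)\le\#\mathscr P_r(x)$. Multiply by $r$, sum using \eqref{e:partition}, and integrate in $x$. This gives $\sum_r\#Z_r\,r^d\lesssim_{\delta,L}1$.

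\medskip\noindent\textbf{Claim 2.} If all three conditions hold, then $g(z)$ is $(\e,r)$-full.

We have $|\gamma_x-\gamma_{x_0}|\le\lambda r$ for $x\in I$. Let $[a,b]\ni t_0$ be the maximal interval in $[0,1]$ on which $|\gamma_{x_0}-\gamma_{x_0}(t_0)|\le\Lambda r$. For each $x$ given by (3), this interval misses $\mathscr P_r(x)$. So it misses $0$ and $1$, and equality holds at $a$ and $b$. All triples in $[a,b]$ have excess at most $\delta r$ for these $\gamma_x$. By the Lipschitz bound, they have excess $\lesssim L\delta r$ for every $\gamma_x$ with $x\in I$.

For small $\delta$ it follows that $\gamma_x([a,b])$ lies within $\e r/8$ of its chord, and that the chord of $\gamma_{x_0}$ has length at least $\Lambda r$. Let $e$ be the unit direction of that chord. The directions of the other chords are within $4\lambda/\Lambda$ of $e$.

Define $[a',b']\subseteq[a,b]$ in the same way, with $10\lambda$ in place of $\Lambda$. For $(x,t)\in I\times[a',b']$, the vector $\gamma_x(t)-\gamma_x(t_0)$ has length at most $12\lambda r$, so it lies within $\e r/4+48\lambda^2r/\Lambda$ of $\R e$. By (2), for large $\Lambda$, the point $g(x,t)$ lies within $\e r$ of the plane
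\[P=g(z)+\{(\xi,A\xi+se):\xi\in\R^{d-1},\ s\in\R\}.\]
The triple $a',t_0,b'$ has small excess. Hence the values of $\langle\gamma_{x_0}(t)-\gamma_{x_0}(t_0),e\rangle$ at $a'$ and $b'$ have opposite signs and modulus at least $5\lambda r$.

Let $\pi_P$ and $\Pi$ be the orthogonal projections onto $P$ and $\R^{d-1}\oplus\R e$. For $w\in P\cap B(g(z),r)$, the map $\Psi=\Pi(\pi_Pg-w)$ differs from $\Pi(g-g(z))$ by less than $2r$ on the box $I\times[a',b']$. So each component of $\Psi$ has opposite signs on the corresponding pair of faces. By the Poincar\'e--Miranda theorem, $\Psi$ has a zero. Since $\Pi$ is injective on $P$, we have $\pi_Pg=w$ there.
\end{proof}

The conclusion of Lemma \ref{l:curves} is obvious for a $d$-dimensional disc of radius $1$.

\subsection{Constructing $F$}
Fix $L=L(d)$ from Lemma \ref{l:iterate}. Consider countably many sets $\Gamma_i$, each a $(d-1,L)$-piece of size $r_i$ or a $d$-disc of radius $r_i$, where the $r_i$ are powers of $2$ and $\sum r_i^d\lesssim1$. A compact set $G\supseteq\bigcup\Gamma_i$ with $\diam G\lesssim1$ is a \emph{web} if
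\begin{equation}\label{e:web}
\text{for $x\in G$ and $0<s\le1$ there is $i$ with }\dist(x,\Gamma_i)\le s\lesssim r_i.
\end{equation}

Suppose a compact set $X$ with $\diam X\lesssim1$ satisfies \eqref{e:web}, and $\dist(\Gamma_i,X)\le r_i$ for all $i$. Then $X\cup\bigcup\Gamma_i$ is a web. Indeed, it is compact because $r_i\to0$. For $x\in\Gamma_i$, either $s\lesssim r_i$ or $x$ is within $s/2$ of $X$. In particular, a web remains a web when we add discs centred on it whose radii satisfy $\sum r^d\lesssim1$.

\begin{lem}\label{l:web}
If $G$ is a web, then $\Hd(G)\lesssim1$. For $0<\e<1$, the sets of points that are not $(\e,r)$-full for $G$ form a $K$-thin family with $K\lesssim_\e1$.
\end{lem}

\begin{proof}
A point of $G\setminus\bigcup\Gamma_i$ is within $Cr_i$ of $\Gamma_i$ for infinitely many $i$. Such points form an $\Hd$-null set, which gives the first assertion.

For $x\in G$ and $r\le1$, choose $y\in\Gamma_i$ with $|x-y|\le\e r/2\lesssim r_i$. If $y$ is $(\e/4,2r)$-full for $\Gamma_i$, then the parallel plane through $x$ shows that $x$ is $(\e,r)$-full for $G$. Now apply Lemma \ref{l:curves}, rescaled, to each $\Gamma_i$ at the scales $\lesssim r_i/\e$, and sum over $i$.
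\end{proof}

We must still control the balls in which several sheets of a web meet. For curves this is done by a geometric martingale in \cite{S}. We use the monotonicity of $s\mapsto\Hd_s(G)$ instead.

\begin{lem}\label{l:merge}
Let $G$ be a $(c,d)$-lower content regular web.
\begin{enumerate}
\item If $(W_r)$ is $K$-thin, $0<\eta\le1$, and $Z_r\subseteq W_r\cap G$ is $\eta r$-separated, then $\sum_r\#Z_r\,r^d\lesssim_{c,K,\eta}1$.
\item For $0<\e_0<1$, we have $\sum_{Q\in\mathrm{BWGL}(G,\e_0)}\ell(Q)^d\lesssim_{c,\e_0}1$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $h(s)=\Hd_s(G)$ is nonincreasing and $\lesssim1$. Suppose $A_1,\dots,A_m\subseteq G$ are at mutual distances greater than $s$, and $\diam A_i+2s\le t$. Then
\begin{equation}\label{e:merge}
\sum_i\big(\Hd_s(A_i)-t^d\big)\le h(s)-h(t).
\end{equation}
To see this, take a cover of $G$ by sets of diameter at most $s$, and for each $i$ replace the sets that meet $A_i$ by their union.

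(1) Let $s=\eta r/4$ and $t=(2K+2)r$, and fix $N\ge2$ with $Nc(\eta/4)^d\ge(2K+2)^d+1$. Apart from at most $NN_r$ points, $Z_r$ splits into groups of $N$ points, each lying in a ball of radius $Kr$. To a group associate $A=G\cap\bigcup_zB(z,s)$, where $z$ runs over the group. Then $\Hd_s(A)\ge Ncs^d\ge t^d+r^d$. By \eqref{e:merge},
\[\#Z_r\,r^d\le NN_rr^d+N\big(h(\eta r/4)-h((2K+2)r)\big).\]
The intervals $[\eta r/4,(2K+2)r]$ have bounded overlap, so we can sum over $r$.

(2) Let $\eta=\e_0/8$, and let $\e<\eta/4$ be small in terms of $c,\eta,d$. Let $V_r$ be the set of $x\in G$ that are $(\e,r)$-full with a plane $P$ such that some $y\in G\cap B(x,r/2)$ has $\dist(y,P)>\eta r$.

For $x\in V_r$, let $A=G\cap B(x,(1+\e)r)$. The part of $A$ within $\e r$ of $P$ has a projection that contains a disc of radius $r$. The set $G\cap B(y,\eta r/4)\subseteq A$ is at distance greater than $\e r$ from that part. Hence, for small $\e$,
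\[\Hd_{\e r}(A)\ge(2r)^d+c(\eta r/4)^d\ge((2+4\e)r)^d+\tfrac c2(\eta r/4)^d.\]
By \eqref{e:merge}, a $3r$-separated subset of $V_r$ has $\lesssim_{c,\eta}r^{-d}(h(\e r)-h(3r))$ points. So $(V_r)$ is thin. By Lemma \ref{l:web}, so is the family $(W_r)$ obtained by adding to $V_r$ the points that are not $(\e,r)$-full.

If $Q\in\mathrm{BWGL}(G,\e_0)$ and $r/4<10^6\ell(Q)\le r/2$, then $x_Q\in W_r$. Part (1) completes the proof.
\end{proof}

As in \cite{H1,V}, we obtain lower regularity by adding flat sets.

\begin{lem}\label{l:discs}
Let $G$ be a web and $K\ge1$. For $r\le\diam G$, let $Z_r\subseteq G$ be such that each point that is not $(1/2,r)$-full for $G$ lies within $Kr$ of $Z_r$. Suppose $\sum_r\#Z_r\,r^d\lesssim1$. Add to $G$ a $d$-disc of radius $r$ centred at each point of each $Z_r$. The result $G'$ is a $((2K+2)^{-d},d)$-lower content regular web.
\end{lem}

\begin{proof}
We have seen that $G'$ is a web. Let $x\in G$ and $R\le(K+1)\diam G$, and choose $r$ with $R/2<(K+1)r\le R$. Then $G'\cap B(x,R)$ contains a disc of radius $r$, or a set that projects onto one. So its content is at least $(R/(K+1))^d$.

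Now let $x\in G'$ and $R\le\diam G'\le3\diam G$. If $\dist(x,G)\le R/2$, then $B(x,R)$ contains a ball of radius $R/2$ centred on $G$, and the previous estimate applies. Otherwise $x$ lies on an added disc of radius greater than $R/2$, and $G'\cap B(x,R)$ contains a disc of radius $R/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nec}]
We may assume $f$ is not constant. Rescale by a power of $\rho$ so that $\rho^d<\LL(f)\le1$, and let $X=f([0,1]^d)$. By Lemmas \ref{l:first} and \ref{l:iterate} and (S2), $X$ is shadowed below $1$ by $(d-1,L)$-pieces of cost $\lesssim1$. Enlarge their sizes to powers of $2$, and discard those with $\dist(\Gamma,X)>r(\Gamma)$. Together with $X$, the rest form a web $G$.

By Lemma \ref{l:web}, we may apply Lemma \ref{l:discs} to $G$ with some $K=K(d)$. This gives a lower content regular web $G'$. Let $Z_r$ be a maximal $r$-separated set of points that are not $(1/2,r)$-full for $G'$. By Lemmas \ref{l:web} and \ref{l:merge}(1), we may apply Lemma \ref{l:discs} to $G'$ with $K=1$. This gives a $(4^{-d},d)$-lower content regular web $F\supseteq E$.

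Lemma \ref{l:web}, Lemma \ref{l:merge}(2) and Theorem \ref{t:AS} give $\Hd(F)+\check\J(F)\lesssim1$, for each value of $C_0$. Finally, $\J(E)\lesssim1$ by Lemma \ref{l:beta}(3).
\end{proof}

\section{Proof of Theorem \ref{t:suf}}

\subsection{Stopping time regions}
Make $\mathscr D^E$ into a tree, rooted at the unique cube $Q_0$ of generation $k_0$. The parent of $(x,k+1)$ is a cube $(y,k)$ with $|x-y|<\rho^k$, chosen with $|x-y|<\rho^k/2$ when possible. Every cube then has a child. Write $R\preceq Q$ if $R$ is $Q$ or a descendant of $Q$. For $\ell(R)\le\ell(Q)$,
\begin{equation}\label{e:nets}
R\preceq Q\implies x_R\in2B_Q,\qquad R\not\preceq Q\implies|x_R-x_Q|\ge\ell(Q)/3.
\end{equation}
For the second implication, when $\ell(R)<\ell(Q)$, note that the ancestor of $R$ of size $\rho\ell(Q)$ has its centre at distance at least $\ell(Q)/2$ from $x_Q$.

By Lemma \ref{l:beta}(1), we can choose planes $P_Q$ such that the numbers $b(Q)=\beta_E^{d,1}(C_0B_Q,P_Q)$ satisfy $\sum_Qb(Q)^2\ell(Q)^d\lesssim\J(E)$. We use small constants $\kappa,\sigma,\tau,\e$, chosen in this order, each small in terms of $d$, $C_0$ and the preceding ones.

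Call $Q$ \emph{flat} if $E\cap C_0B_Q$ lies within $\e\ell(Q)$ of $P_Q$. A single point is $P_Q$-separated, so $b(Q)\ge(\e/C_0)^{d+1}$ for all other cubes. Thus
\begin{equation}\label{e:nonflat}
\sum_{Q\text{ not flat}}\ell(Q)^d\lesssim_\e\J(E).
\end{equation}
If $Q$ has a flat child $R$, the centres of all its children lie in $C_0B_R$, and hence near $P_R$. So every cube has $\lesssim1$ flat children. With \eqref{e:nonflat}, this shows that each generation is finite.

We now define \emph{tops}, beginning with $Q_0$. If a top $T$ is not flat, let $S(T)=\{T\}$. If $T$ is flat, let $\pi$ be the orthogonal projection onto $P_T$. Call $Q\preceq T$ \emph{steep} if there are $x,y\in E\cap6B_Q$ with
\begin{equation}\label{e:steep}
|x-y|\ge\rho\ell(Q)/3,\qquad|\pi x-\pi y|<|x-y|/2.
\end{equation}
The cube $T$ is not steep. Let $S(T)$ consist of the $Q\preceq T$ such that every $Q'$ with $Q\preceq Q'\preceq T$ is flat and not steep. In both cases, let $\Next(T)$ be the set of children of cubes in $S(T)$ that are not themselves in $S(T)$. These are the new tops.

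Fix a flat top $T$, and write $S=S(T)$, $S^+=S\cup\Next(T)$ and $y_Q=\pi x_Q$. For $Q,Q'\in S^+$,
\begin{equation}\label{e:cone}
|x_Q-x_{Q'}|\ge\ell(Q)/3\implies|y_Q-y_{Q'}|\ge|x_Q-x_{Q'}|/2.
\end{equation}
Indeed, let $Q^*\succeq Q$ be the smallest cube in $S$ with $4\ell(Q^*)\ge|x_Q-x_{Q'}|$. Both centres lie in $6B_{Q^*}$, they are at least $\rho\ell(Q^*)/3$ apart, and $Q^*$ is not steep.

By \eqref{e:nets} and \eqref{e:cone}, the discs $D_Q=P_T\cap B(y_Q,\ell(Q)/13)$ of incomparable cubes in $S^+$ are disjoint. So if $\mathscr A\subseteq S^+$ consists of pairwise incomparable cubes of size at most $s$, with centres in a ball of radius $s$, then
\begin{equation}\label{e:anti}
\sum_{Q\in\mathscr A}\ell(Q)^d\lesssim s^d.
\end{equation}

\subsection{Packing the tops}
We bound the steep cubes by the Dirichlet integral of an approximating graph, after discarding regions of low density. This strategy comes from David and Semmes \cite{DS} and L\'eger \cite{L}. Since $E$ carries no measure, we measure density by the steep cubes themselves.

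\begin{lem}\label{l:steep}
For every flat top $T$,
\[\sum_{\substack{R\in\Next(T)\\R\text{ steep}}}\ell(R)^d\le\tfrac12\ell(T)^d+C\sum_{Q\in S(T)}b(Q)^2\ell(Q)^d.\]
\end{lem}

\begin{proof}
It suffices to bound the sum over a finite family $\mathscr R$ of steep cubes in $\Next(T)$. Identify $P_T$ with $\R^d$ and write $H=\R^d\oplus H'$. Call $Q\in S^+$ \emph{dense} if
\[\sum\{\ell(R)^d:R\in\mathscr R,\ R\preceq Q,\ \ell(R)\le\sigma\ell(Q)\}>\kappa\ell(Q)^d.\]
Let $S'$ be the finite set of $Q\in S$ such that all cubes from $Q$ up to $T$ are dense. Let $\mathscr M$ be the set of maximal cubes in $S^+$ that are not dense. Each $R\in\mathscr R$ satisfies $R\preceq Q$ for some $Q\in\mathscr M$. Let $\mathscr M_1$ consist of the $Q\in\mathscr M$ for which some such $R$ has $\ell(R)>\sigma\ell(Q)$. By \eqref{e:anti},
\begin{equation}\label{e:split}
\sum_{R\in\mathscr R}\ell(R)^d\le C\kappa\ell(T)^d+C\sum_{Q\in\mathscr M_1}\ell(Q)^d.
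\end{equation}
Fix $\kappa$ so that $C\kappa\le1/4$. We fix $\sigma$ in Claim 1. After that, implicit constants may depend on $\kappa$ and $\sigma$, but not on $\tau$ or $\e$.

\medskip\noindent\textbf{Claim 1.} If $Q\in S'$ and $A$ is an affine map from $\R^d$ to a Hilbert space, then
\[\|A\|_Q:=|A(y_Q)|+\ell(Q)|DA|\lesssim_{\kappa,\sigma}\ell(Q)^{-d}\sum_{R\in\mathscr R,\,R\preceq Q}\ell(R)^d|A(y_R)|.\]

By taking a component, we may assume $A$ is scalar and $\|A\|_Q=1$. The set $\{|A|\le2\sigma\}\cap B(y_Q,3\ell(Q))$ has volume at most $C_d\sigma\ell(Q)^d$. It contains $D_R$ whenever $R\preceq Q$, $\ell(R)\le\sigma\ell(Q)$ and $|A(y_R)|\le\sigma$. For small $\sigma$, these $R$ contribute at most $\kappa\ell(Q)^d/2$ to the sum defining density. The other cubes in that sum prove the claim.

\medskip\noindent\textbf{Claim 2.} For $Q\in S'$, the plane $P_Q$ is the graph of an affine map $A_Q:\R^d\to H'$ with $|DA_Q|\lesssim1$.

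Let $\nu$ be the least singular value of $\pi$ on the direction space of $P_Q$. There is a unit vector $e\in\R^d$ with $|\langle w,e\rangle|\le\nu|w|$ for all $w$ in that space. By flatness, $|\langle y_R-y_Q,e\rangle|\le2(\nu+\e)\ell(Q)$ for $R\preceq Q$. Claim 1 and \eqref{e:anti} give $1\lesssim\nu+\e$, so $\nu\gtrsim1$.

\medskip
For $Q\in S'$, let $\mathscr R(Q)=\{R\in\mathscr R:x_R\in20B_Q,\ \ell(R)\le\ell(Q)\}$ and
\[\alpha(Q)=\ell(Q)^{-d-1}\sum_{R\in\mathscr R(Q)}\ell(R)^d\dist(x_R,P_Q)\lesssim\e.\]
Suppose $Q,Q'\in S'$ satisfy $\ell(Q)\le\ell(Q')\le\ell(Q)/\rho$ and $|y_Q-y_{Q'}|\le6\ell(Q')$. We then call $Q'$ a \emph{neighbour} of $Q$. By \eqref{e:cone}, every $R\in\mathscr R$ with $R\preceq Q$ lies in $\mathscr R(Q)\cap\mathscr R(Q')$. Claims 1 and 2 give
\begin{equation}\label{e:coherent}
\|A_Q-A_{Q'}\|_Q\lesssim(\alpha(Q)+\alpha(Q'))\ell(Q).
\end{equation}

\medskip\noindent\textbf{Claim 3.} $\displaystyle\sum_{Q\in S'}\alpha(Q)^2\ell(Q)^d\lesssim\tau^2\ell(T)^d+\tau^{-2d}\sum_{Q\in S}b(Q)^2\ell(Q)^d$.

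Fix $Q$, write $d_R=\dist(x_R,P_Q)$, and consider the $R\in\mathscr R(Q)$ with $d_R>\tau\ell(R)$. Selecting greedily in decreasing order of $d_R$, we find a $P_Q$-separated set of centres $x_i$, at distances $d_i$ from $P_Q$, such that each of these $R$ has $d_R\le d_i$ and $|x_R-x_i|\le4d_i$ for some $i$. By \eqref{e:anti}, these $R$ satisfy
\[\sum_R\ell(R)^dd_R\lesssim\tau^{-d}\sum_id_i^{d+1}\lesssim\tau^{-d}b(Q)\ell(Q)^{d+1}.\]
For the other $R$ we use the Cauchy--Schwarz inequality and \eqref{e:anti}. Altogether,
\[\alpha(Q)^2\ell(Q)^d\lesssim\tau^{-2d}b(Q)^2\ell(Q)^d+\tau^2\sum_{R\in\mathscr R(Q)}\frac{\ell(R)^2}{\ell(Q)^2}\ell(R)^d.\]
Each $R$ belongs to $\mathscr R(Q)$ for $\lesssim1$ cubes $Q$ in each generation. Summing over $Q$ and using \eqref{e:anti} proves the claim.

\medskip\noindent\textbf{Claim 4.} $\displaystyle\sum_{Q\in\mathscr M_1}\ell(Q)^d\lesssim\sum_{Q\in S'}\alpha(Q)^2\ell(Q)^d$.

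Let $S'_k$ be the cubes of generation $k$ in $S'$, and let $U_k=\bigcup_{Q\in S_k'}B(y_Q,2\rho^k)\subseteq\R^d$. The points $y_Q$, $Q\in S_k'$, are $\rho^k/2$-separated. Choose smooth $\varphi_Q\ge0$, supported in $B(y_Q,3\rho^k)$, with $|D^i\varphi_Q|\lesssim\rho^{-ik}$ for $i\le2$ and $\sum_{Q\in S'_k}\varphi_Q=1$ on $U_k$. Put
\[w_k=\sum_{Q\in S_k'}\varphi_QA_Q,\qquad\psi_Q=\varphi_Q(A_Q-w_{k-1})\quad(Q\in S'_k,\ Q\ne T),\qquad u=\sum_Q\psi_Q.\]
We have $A_T=0$, and $U_k\subseteq U_{k-1}$ below the generation of $T$. By induction, the terms of $u$ of generation at most $k$ sum to $w_k$ on $U_k$.

Let $\alpha^*(Q)$ be the sum of $\alpha$ over the neighbours of $Q$. For $Q\in S'_k$, the support of $\psi_Q$ lies in $U_{k-1}$, so \eqref{e:coherent} gives $|D^i\psi_Q|\lesssim\alpha^*(Q)\ell(Q)^{1-i}$ for $i\le2$. Since $\alpha^*\lesssim\e$, we conclude that
\begin{equation}\label{e:close}
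|u-A_Q|\lesssim\e\ell(Q)\quad\text{on }B(y_Q,2\ell(Q)),\text{ for }Q\in S'.
\end{equation}
If $\ell(Q')\le\ell(Q)$, integration by parts gives
\[\Big|\int\langle D\psi_Q,D\psi_{Q'}\rangle\Big|\lesssim\big(\alpha^*(Q)^2+\alpha^*(Q')^2\big)\frac{\ell(Q')}{\ell(Q)}\ell(Q')^d.\]
In a given generation, the supports meet for $\lesssim(\ell(Q)/\ell(Q'))^d$ choices of $Q'$ when $Q$ is fixed, and for $\lesssim1$ choices of $Q$ when $Q'$ is fixed. Hence
\begin{equation}\label{e:energy}
\int|Du|^2\lesssim\sum_{Q\in S'}\alpha^*(Q)^2\ell(Q)^d\lesssim\sum_{Q\in S'}\alpha(Q)^2\ell(Q)^d.
\end{equation}

Let $Q\in\mathscr M_1$. By \eqref{e:steep}, there are $x,y\in E\cap8B_Q$ with $|x-y|\ge\rho\sigma\ell(Q)/3$ and $|\pi x-\pi y|<|x-y|/2$. For small $\e$ this excludes $Q=T$, so the parent $\hat Q$ of $Q$ is in $S'$. Both points lie within $\e\ell(\hat Q)$ of $P_{\hat Q}$, which forces $|DA_{\hat Q}|\ge1$. By \eqref{e:close} for $\hat Q$ and the Poincar\'e inequality, $\int_{D_Q}|Du|^2\gtrsim\ell(Q)^d$. These discs are disjoint, so \eqref{e:energy} proves the claim.

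\medskip
The lemma follows from \eqref{e:split} and Claims 3 and 4 by taking $\tau$ small.
\end{proof}

All parameters are now fixed. A top other than $Q_0$ is either not flat, or a flat child of a top that is not flat, or a steep member of $\Next(T)$ for a flat top $T$. Let $\Sigma_k<\infty$ be the sum of $\ell(T)^d$ over the tops of generation at most $k$. By \eqref{e:nonflat} and Lemma \ref{l:steep}, $\Sigma_k\le C\J(E)+\Sigma_k/2$. Therefore
\begin{equation}\label{e:tops}
\sum_{T}\ell(T)^d\lesssim\J(E).
\end{equation}

\subsection{Constructing $f$}
We insert one Lipschitz map for each top into a nested family of cubes, as in the construction of space-filling Sobolev maps \cite{HT}. Here the size of each cube is tied to the size of its top, and this is what controls $\Lip f$.

A top $T$ that is not flat may have many children $R_1,\dots,R_N$. Replace it by copies $T=T^1,\dots,T^N$ with the same centre and size. Set $\Next(T^i)=\{R_i,T^{i+1}\}$ for $i<N$, and $\Next(T^N)=\{R_N\}$. We count the copies as tops. Since $N\ell(T)^d=\rho^{-d}\sum_i\ell(R_i)^d$, the bound \eqref{e:tops} still holds.

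For a flat top $T$, let $Z(T)$ be the set of limits of centres along infinite branches of $S(T)$. For other tops let $Z(T)=\emptyset$. We work on $I_0=[-\frac12,\frac12]^d$ and put $c=1/(400\sqrt d)$.

\begin{lem}\label{l:block}
For each top $T$ there are disjoint closed cubes $I_R\subseteq\frac12I_0$ of side $c\ell(R)/\ell(T)$, for $R\in\Next(T)$, and a $C\ell(T)$-Lipschitz map $u_T:I_0\to H$ such that
\[u_T=x_T\text{ on }\partial I_0,\qquad u_T=x_R\text{ on }I_R,\qquad Z(T)\subseteq u_T\Big(I_0\setminus\bigcup_RI_R\Big).\]
\end{lem}

\begin{proof}
If $T$ is not flat there are at most two cubes. Centre them at $\pm e_1/8$ and use Kirszbraun's theorem.

If $T$ is flat, let $Y=Z(T)\cup\{x_R:R\in\Next(T)\}\subseteq2B_T$. Identify $P_T$ with $\R^d$ and put $\iota(a)=(\pi a-\pi x_T)/(16\ell(T))\in B(0,1/8)$. By \eqref{e:nets} and \eqref{e:cone}, and a passage to the limit along branches, distinct $a,a'\in Y$ satisfy
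\[|\iota(a)-\iota(a')|\ge\frac{|a-a'|}{32\ell(T)},\qquad\text{and}\qquad|a-a'|\ge\ell(R)/3\ \text{ if }a=x_R.\]
Centre $I_R$ at $\iota(x_R)$. It lies within distance $|\iota(x_R)-\iota(a')|/8$ of its centre, for every other $a'\in Y$. Define $u_T$ on $\partial I_0$ and on the $I_R$ as required, and put $u_T(\iota(z))=z$ for $z\in Z(T)$. This map is $C\ell(T)$-Lipschitz, and we extend it to $I_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:suf}]
Give $Q_0$ depth $0$, and give the members of $\Next(T)$ depth one more than $T$. Put $J_{Q_0}=I_0$. Given $J_T$, let $h_T:I_0\to J_T$ be the homothety, and put $J_R=h_T(I_R)$ for $R\in\Next(T)$. If $T$ has depth $m$, then
\[\ell(T)=\lambda_m\ell(J_T),\qquad\text{where }\lambda_m=c^{-m}\ell(Q_0).\]
Let $V_m$ be the union of the disjoint cubes $J_T$ of depth $m$. By \eqref{e:tops},
\begin{equation}\label{e:volumes}
\sum_m\lambda_m^d|V_m|=\sum_T\ell(T)^d\lesssim\J(E).
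\end{equation}

Let $f_0=u_{Q_0}$. Obtain $f_m$ from $f_{m-1}$ by replacing the constant value $x_T$ on each $J_T$ of depth $m$ by $u_T\circ h_T^{-1}$. The boundary values agree, so $f_m$ is $C\lambda_m$-Lipschitz. On $J_T$, this map and all later ones take values in $B(x_T,C\ell(T))$. By \eqref{e:tops}, the largest size of a top of depth $m$ tends to $0$. So $f_m$ converges uniformly to a continuous map $f$, and $f=f_m$ outside $V_{m+1}$.

The image of $f$ contains every $x_T$ and every $Z(T)$. Below any cube $Q$ there is a top, or an infinite branch that stays in the region of $Q$. So the image meets $2B_Q$ for every $Q\in\mathscr D^E$. Being compact, it contains $E$.

Finally, let $x\notin V_{m+1}$ and $y\in I_0$. Then
\[|f(x)-f(y)|\le C\lambda_{m+1}|x-y|+|f(y)-f_{m+1}(y)|.\]
The last term vanishes unless $y\in V_{m+2}$. In that case $y\in\frac12J_T$ for some $T$ of depth $m+1$, while $x\notin J_T$. The term is then
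\[\lesssim\ell(T)=\lambda_{m+1}\ell(J_T)\le4\lambda_{m+1}|x-y|.\]
Thus $\Lip f\lesssim\lambda_m$ on $V_m\setminus V_{m+1}$. By \eqref{e:volumes}, the set $\bigcap_mV_m$ is null and $\LL(f)\lesssim\J(E)$.
\end{proof}

\end{document}
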